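\documentclass[10pt]{amsart}
\usepackage{amssymb,amsfonts,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{exam}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\frakm}{{\mathfrak m}}
\newcommand{\frakU}{{\mathfrak U}}
\newcommand{\frakX}{{\mathfrak X}}
\newcommand{\frakY}{{\mathfrak Y}}
\newcommand{\frakZ}{{\mathfrak Z}}
\newcommand{\bA}{{\mathbb A}}
\newcommand{\bB}{{\mathbb B}}
\newcommand{\bD}{{\mathbb D}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bL}{{\mathbb L}}
\newcommand{\bM}{{\mathbb M}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bT}{{\mathbb T}}
\newcommand{\bV}{{\mathbb V}}
\newcommand{\Zp}{{\mathbb Z_p}}
\newcommand{\Qp}{{\mathbb Q_p}}
\newcommand{\calA}{{\mathcal A}}
\newcommand{\calD}{{\mathcal D}}
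\newcommand{\calE}{{\mathcal E}}
\newcommand{\calF}{{\mathcal F}}
\newcommand{\calG}{{\mathcal G}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\calI}{{\mathcal I}}
\newcommand{\calM}{{\mathcal M}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calQ}{{\mathcal Q}}
\newcommand{\calS}{{\mathcal S}}
\newcommand{\rH}{{\mathrm H}}
\newcommand{\FF}{{\mathrm{FF}}}
\newcommand{\GL}{{\mathrm{GL}}}
\newcommand{\LS}{{\mathrm{LS}}}
\newcommand{\Fil}{{\mathrm{Fil}}}
\newcommand{\dR}{{\mathrm{dR}}}
\newcommand{\cris}{{\mathrm{cris}}}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title[Purity in codimension two]{Purity in codimension two for crystalline local systems and prismatic $F$-crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\frakX$ be a smooth $p$-adic formal scheme over $\calO_K$, and let $\frakU$ be the complement of a closed subset of codimension at least two in the special fiber. We show that every crystalline $\Zp$-local system on the generic fiber of $\frakU$ extends uniquely to the generic fiber of $\frakX$. There is no restriction on $p$, on the ramification or on the weights. Equivalently, analytic prismatic $F$-crystals satisfy Zariski--Nagata purity. The main step is a Hartogs theorem for lattices in relative $(\varphi,\Gamma)$-modules over the Robba ring.
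\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{Sec-Introduction}

By the theorem of Zariski and Nagata, a local system on a regular scheme extends across any closed subset of codimension two. Two $p$-adic versions of this statement are known. In characteristic $p$, Kedlaya \cite{Ked} and Shiho \cite{Shi} proved it for $F$-isocrystals on smooth varieties. In mixed characteristic, Vasiu and Zink \cite{VZ} proved it for $p$-divisible groups and abelian schemes when the ramification is small, and they showed that it fails when the ramification is large.

Prismatic cohomology has provided integral coefficients of arbitrary weight. Let $K$ be a complete discretely valued field of mixed characteristic $(0,p)$ with perfect residue field $k$, and let $\frakX$ be a smooth $p$-adic formal scheme over $\calO_K$ with generic fiber $X$. Bhatt--Scholze \cite{BS} and Min--Wang \cite{MW} identified Laurent prismatic $F$-crystals on $\frakX$ with $\Zp$-local systems on $X$. Min and Wang asked for a similar description of the category $\LS^{\cris}(X,\Zp)$ of crystalline local systems. It was found by Du--Liu--Moon--Shimizu \cite{DLMS} and Guo--Reinecke \cite{GR}: crystalline local systems are the same as analytic prismatic $F$-crystals. They form a stack on the special fiber of $\frakX$, so one can ask whether they satisfy purity there. We show that they do.

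\begin{thm}[Theorem \ref{Thm-purity} and Corollary \ref{Cor-prismatic}]\label{Intro-A}
Let $\frakU\subset\frakX$ be an open formal subscheme whose complement has codimension at least $2$ in the special fiber, and let $U$ be its generic fiber. Then restriction is an equivalence of categories
\[
\LS^{\cris}(X,\Zp)\xrightarrow{\simeq}\LS^{\cris}(U,\Zp).
\]
Equivalently, restriction from $\frakX$ to $\frakU$ is an equivalence on analytic prismatic $F$-crystals.
\end{thm}

The part of $X$ that has been removed is large. If $\frakX$ is the formal affine plane and $\frakU$ is the complement of the origin, then $X$ is the closed bidisc and $U=\{\max(|x|,|y|)=1\}$. The theorem produces a local system on the whole open bidisc. So it is an extension theorem of Hartogs type, like that of Griffiths \cite{Gri} for holomorphic maps into negatively curved manifolds. It fails for crystalline $\Qp$-local systems without a lattice, and it fails for $\Zp$-local systems which are not crystalline (Examples \ref{Exam-rational} and \ref{Exam-finite}).

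\begin{rmk}
The purity theorem of Moon \cite{Moon}, which follows earlier work of Tsuji, and the pointwise criterion of Guo--Yang \cite{GY} start with a local system on all of $X$ and decide whether it is crystalline. In \cite{VZ}, too, the basic case is that of a $p$-divisible group already given on the whole generic fiber. In Theorem \ref{Intro-A} the problem is to construct the local system. We use Shiho's theorem at the beginning of the proof and Moon's theorem at the end.
\end{rmk}

\begin{rmk}
The obvious approach is to extend the filtered $F$-isocrystal and then recover a local system from it. There are two obstacles. The Hodge filtration may acquire points of indeterminacy. Moreover, as pointed out in \cite{MW}, we lack a relative form of the theorem that weakly admissible implies admissible. We do not prove such a theorem. We do obtain that being associated with a $\Zp$-local system can be checked away from codimension two (Corollary \ref{Cor-admissible}).
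\end{rmk}

The proof rests on a second result, which needs neither good reduction nor a crystalline hypothesis. A $\Zp$-local system $\bL$ on a rigid space $X$ has a relative $(\varphi,\Gamma)$-module over the Robba ring \cite{KL}. We view it as the vector bundle $\bL\otimes\calO$ on the relative Fargues--Fontaine curve $\FF_X$.

\begin{thm}[Corollary \ref{Cor-Hartogs}]\label{Intro-B}
Let $X$ be a smooth connected affinoid over $K$, and let $U\subset X$ be a quasi-compact open subspace such that $\calO(X)\to\calO(U)$ is bijective. Let $\calF$ be a vector bundle on $\FF_X$. If $\calF|_U\simeq\bL\otimes\calO$ for a $\Zp$-local system $\bL$ on $U$, then $\bL$ and this isomorphism extend uniquely to $X$.

In particular, a $\Zp$-local system on $U$ extends to $X$ if and only if its relative $(\varphi,\Gamma)$-module over the Robba ring does.
\end{thm}

Nothing is assumed about the slopes of $\calF$ outside $U$. The theorem applies, for example, to the Hartogs figures $\{|x|=1\}\cup\{|y|\leq|p|^m\}$ in the bidisc. We prove a version which allows a blow-up of $X$, and this deals with both obstacles at once.

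The idea is to study the space $\calM$ of lattices in $\calF$. It is \'etale over $X$, and $\bL$ is a section of it over $U$. By bounding the periods of a lattice and of its dual, we enclose this section in a connected quasi-compact open $Z\subset\calM$ whose reduction is proper over an affine scheme. Serre vanishing then gives many functions on $Z$. Each of them restricts to $U$, and so comes from $X$. This forces $Z=X$.

Theorem \ref{Intro-A} has the following geometric consequences. Let $e$ be the absolute ramification index of $K$.

\begin{cor}[Corollary \ref{Cor-geometric}]
Let $\frakU\subset\frakX$ be as in Theorem \ref{Intro-A}.

$(1)$ For a smooth proper morphism $f:\frakY\to\frakU$, the local systems $R^if_{\eta*}\Zp$ modulo torsion extend to crystalline local systems on $X$.

$(2)$ If $e<p-1$, every $p$-divisible group on the formal scheme $\frakU$ extends uniquely to $\frakX$.
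\end{cor}

\begin{rmk}
The description of a space of trivializations as a closed subspace of a Banach--Colmez space goes back to Scholze--Weinstein \cite{SW13}. Our treatment of $\calM$ is guided by the conjecture of Hansen and Scholze that local Shimura varieties are Stein. For recent work on that conjecture, which also uses bounds on lattices, see \cite{Yang}. We do not use the conjecture or any of its known cases.
\end{rmk}

\section{Local construction}\label{Sec-local}

Let $\pi$ be a uniformizer of $K$ and let $C$ be a completed algebraic closure of $K$. Rigid spaces are regarded as adic spaces, and as diamonds when convenient. A geometric point is a map from $\Spa(L,L^+)$, where $L$ is complete and algebraically closed and $L^+$ is an open bounded valuation subring. Formal models are flat over $\calO_K$, and $\frakZ_k$ denotes the special fiber of $\frakZ$.

For a perfectoid space $S$ over $\Qp$, let $\FF_S$ be the Fargues--Fontaine curve of $S^{\flat}$, and let $\infty\subset\FF_S$ be the divisor given by $S$. A \emph{vector bundle on $\FF_X$}, for a rigid space $X$, is a compatible family of vector bundles on $\FF_S$ for all perfectoid spaces $S$ over $X$. By $v$-descent \cite[Proposition II.2.1]{FS}, it is enough to give it on the affinoid perfectoid objects of the pro-\'etale site. A \emph{modification} of a bundle is another bundle, with an isomorphism between the two away from $\infty$ which is meromorphic along $\infty$. We use the following facts.

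\begin{enumerate}
\item[(F1)] The Harder--Narasimhan polygon of a bundle is upper semicontinuous. So the slopes are bounded over a quasi-compact base, and the locus where all slopes are zero is open. The functor $\bV\mapsto\bV\otimes\calO$ identifies pro-\'etale $\Qp$-local systems with the bundles whose slopes are everywhere zero (\cite{KL}; see \cite[Theorem II.2.19, Corollary II.2.20]{FS}).
\item[(F2)] If all slopes of $\calG$ are everywhere negative, then the $v$-sheaf $\calH^0(\calG)$ is zero and the $v$-sheaf $\calH^1(\calG)$ is separated over the base \cite[Propositions II.3.4, II.3.5]{FS}.
\item[(F3)] The category of vector bundles on $\FF_{\Spa(L,L^+)}$ does not depend on $L^+$. Indeed, it is the category of $\varphi$-modules over the Robba ring of $L^{\flat}$ \cite{KL}.
\item[(F4)] Let $V=\Spa(B,B^{\circ})$ be a smooth connected affinoid. Its completed universal cover $\widetilde V=\Spa(Q,Q^+)$ is affinoid perfectoid \cite[Lemma 10.1.6]{SW20}. Here $Q^+$ is the $p$-adic completion of $\varinjlim B'^{\circ}$, where $B'$ runs through the pointed connected finite \'etale covers of $B$.
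\end{enumerate}

Throughout this section, $X=\Spa(A,R)$ is a smooth connected affinoid of dimension $d$. The ring $R=A^{\circ}$ is a Noetherian normal domain, topologically of finite type over $\calO_K$. We fix a quasi-compact open $U\subset X$ such that
\begin{equation}\label{Equ-Hartogs}
A\xrightarrow{\simeq}\calO(U).
\end{equation}

\begin{lem}\label{Lem-faithful}
$(1)$ The space $U$ is connected and $\calO^+(U)=R$.

$(2)$ Restriction from $X$ to $U$ is fully faithful on vector bundles, on finite \'etale covers and on $\Zp$-local systems.
\end{lem}
\begin{proof}
$(1)$ The ring $\calO(U)$ is a domain, so $U$ is connected. Since $U$ is reduced and quasi-compact, $\calO(U)$ is a Banach algebra for the supremum norm. By the open mapping theorem, \eqref{Equ-Hartogs} is a homeomorphism. So it identifies the power-bounded elements.

$(2)$ A vector bundle on $X$ is a direct summand of a free one, so it has the same sections on $X$ and on $U$. Apply this to bundles of homomorphisms. The other two cases follow, because a finite \'etale cover is given by an algebra in vector bundles.
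\end{proof}

Let $S'\to\Spec A$ be a projective birational morphism with $S'$ regular and integral. Let $S^{\circ}\subset\Spec A$ be the largest open over which it is an isomorphism. We assume that the analytification of $S^{\circ}$ contains $U$. Write $b:X'\to X$ for the analytification of $S'\to\Spec A$. Then $X'$ is smooth and connected, and we regard $U$ also as an open subspace of $X'$. The aim of this section is the following theorem.

\begin{thm}\label{Thm-local}
Let $\calE$ be a vector bundle of rank $n$ on $\FF_X$, and let $\calF$ be a modification of $b^*\calE$ on $\FF_{X'}$. Suppose that $\calF|_U\simeq\bL\otimes\calO$ for a $\Zp$-local system $\bL$ on $U$. Then $\bL$ and this isomorphism extend uniquely to $X'$. Moreover, $\bL$ extends to a $\Zp$-local system on $X$.
\end{thm}

We begin with the space of lattices. Let $\calM_{\infty}$ be the $v$-sheaf over $X'$ of isomorphisms $v:\calO^n\xrightarrow{\simeq}\calF$, and put
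\[
\calM=\calM_{\infty}/\GL_n(\Zp).
\]
By (F1), $\calM_{\infty}$ is a $\GL_n(\Qp)$-torsor over the open locus $\Omega\subset X'$ where the slopes of $\calF$ vanish. Pro-\'etale locally on $\Omega$, the sheaf $\calM$ is therefore a disjoint union of copies of the base. By \cite[Proposition 10.11, Lemma 15.6]{Sch17}, $\calM$ is a rigid space, separated and \'etale over $X'$. It classifies $\Zp$-local systems $\bT$ with an isomorphism $\bT\otimes\calO\simeq\calF$. So $\bL$ gives a section $U\to\calM$. This is an open immersion, and we denote its image by $\Sigma$.

Let $\widetilde X=\Spa(P,P^+)$ be the completed universal cover of $X$, and fix a $K$-embedding $C\to P$. Put
\[
T=X'\times_X\widetilde X,\qquad \widetilde\calM=\calM_{\infty}\times_X\widetilde X,\qquad G=\GL_n(\Zp)\times\pi_1(X).
\]
Then $T$ is a quasi-compact and quasi-separated diamond, $G$ is profinite, and $\widetilde\calM\to\calM$ is a $G$-torsor.

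We define coordinates on $\widetilde\calM$ by evaluating $v$ away from $\infty$. Choose $p^{\flat}=(p,p^{1/p},\dots)\in C^{\flat}$. Let $j>1$ be an integer prime to $p$. For an affinoid perfectoid $S=\Spa(Q,Q^+)$ over $C$, consider the untilt of $S^{\flat}$ given by
\[
Q_j^+=W(Q^{\flat+})/(p-[p^{\flat}]^j),\qquad Q_j=Q_j^+[1/p].
\]
It defines a divisor $D_j\subset\FF_S$ of degree one. The ratio $\log|p|/\log|[p^{\flat}]|$ is well defined on $\FF_S$ up to powers of $p$. It equals $j$ on $D_j$ and $1$ on $\infty$. Hence the $D_j$ are disjoint from each other and from $\infty$. There is a functorial ring homomorphism
\begin{equation}\label{Equ-reduction}
Q_j^+\to Q^{\flat+}/p^{\flat}=Q^+/p,\qquad g\mapsto\bar g.
\end{equation}
For a geometric point $\Spa(L,L^+)$, this map for $(L,\calO_L)$ identifies the residue fields of $L_j$ and $L$. An element of $\calO_{L_j}$ lies in $L_j^+$ if and only if its residue class lies in $L^+/\frakm_L$.

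The sheaf $\bA_j:S\mapsto Q_j$ on $\Spd C=\Spd C_j$ is the diamond of the affine line over $C_j$. Its open subsheaf $S\mapsto Q_j^+$ is the closed unit disc, which is quasi-compact.

By (F1), we can choose a non-empty finite set $J$ of such integers $j$ whose cardinality exceeds every slope of $\calF$ and of $\calF^{\vee}$. Put $D=\sum_{j\in J}D_j$. For $j\in J$, the restriction of $\calE_{\widetilde X}$ to $D_j$ is a finite projective $P_j$-module $E_j$. Since $D_j$ does not meet $\infty$, the restriction of $\calF_T$ to $D_j$ is the pullback of $E_j$. Choose finite sets of generators of $E_j$ and of $E_j^{\vee}$. A point of $\widetilde\calM$ gives a basis $v_1,\dots,v_n$ of $\calF$, with dual basis $v_1^{\vee},\dots,v_n^{\vee}$. By the \emph{coordinates} we mean the finitely many maps
\[
g=\langle v_i|_{D_j},\lambda\rangle\quad\text{or}\quad g=\langle \epsilon,v_i^{\vee}|_{D_j}\rangle,\qquad g:\widetilde\calM\to\bA_j,
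\]
where $\lambda\in E_j^{\vee}$ and $\epsilon\in E_j$ run through the chosen generators. We write $j(g)$ for the index $j$ of $g$.

\begin{lem}\label{Lem-compact}
The open subspace $W\subset\widetilde\calM$ on which $|g|\leq1$ for every coordinate $g$ is quasi-compact.
\end{lem}
\begin{proof}
It suffices to show that the coordinates define a closed immersion
\[
\widetilde\calM\to T\times_{\Spd C}\prod_g\bA_{j(g)},
\]
for then $W$ is closed in the product of $T$ with finitely many closed discs.

The chosen generators embed $E_j$ and $E_j^{\vee}$ as direct summands of free modules. So $\calH^0(\calF|_D)^n\times_T\calH^0(\calF^{\vee}|_D)^n$ is a closed subsheaf of the target. By the choice of $J$, the bundle $\calF(-D)$ has negative slopes. By (F2) there is an exact sequence of $v$-sheaves on $T$
\[
0\to\calH^0(\calF)\to\calH^0(\calF|_D)\to\calH^1(\calF(-D))
\]
whose last term is separated. Thus $\calH^0(\calF)$ is closed in $\calH^0(\calF|_D)$. The same holds for $\calF^{\vee}$.

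Finally, sections $v_1,\dots,v_n$ of $\calF$ and $w_1,\dots,w_n$ of $\calF^{\vee}$ are dual bases if and only if $\langle v_i,w_{i'}\rangle=\delta_{ii'}$ for all $i,i'$. These pairings lie in $\calH^0(\calO)=\underline{\Qp}$, so this is a closed condition as well.
\end{proof}

The preimage of $\Sigma$ in $\widetilde\calM$ is quasi-compact. After multiplying the chosen generators by a power of $p$, we may assume that it lies in $W$. A quasi-compact open of $\widetilde\calM=\varprojlim_H\widetilde\calM/H$ is stable under some open subgroup $H$ of $G$. Hence
\[
\widetilde Z=\bigcap_{\gamma\in G}\gamma W
\]
is a finite intersection. As $\widetilde\calM$ is quasi-separated, $\widetilde Z$ is quasi-compact and open. It is the preimage of a quasi-compact open subspace of $\calM$ containing $\Sigma$. We let $Z$ be the connected component of this subspace which contains $\Sigma$.

The coordinates are not functions on $Z$. They live on an infinite cover, and they take values in other untilts. We now show that their reductions still give functions on a special fiber of $Z$.

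\begin{lem}\label{Lem-functions}
There are an open normal subgroup $H\subset G$, an integer $N\geq1$ and a finite affinoid cover $Z=\bigcup_{\alpha}V_{\alpha}$ with the following properties.

$(1)$ Let $z:\Spa(L,L^+)\to Z$ be a geometric point and let $\tilde z$ be a lift to $\widetilde Z$. For each coordinate $g$, the element $\bar g(\gamma\tilde z)\in L^+/p$ depends only on the class of $\gamma$ in $G/H$. Consequently the polynomial
\[
\Phi_z(t)=\prod_g\prod_{\gamma\in G/H}\bigl(t-\bar g(\gamma\tilde z)\bigr)=t^r+a_1(z)t^{r-1}+\dots+a_r(z)
\]
does not depend on $\tilde z$.

$(2)$ There are $f_{i,\alpha}\in\calO^+(V_{\alpha})$ such that $f_{i,\alpha}(z)\equiv a_i(z)^N\pmod p$ at every geometric point $z$ of $V_{\alpha}$.
\end{lem}
\begin{proof}
Take any finite cover by connected affinoids. Let $V=\Spa(B,B^{\circ})$ be one of them, and let $\widetilde V=\Spa(Q,Q^+)$ be as in (F4). The $G$-torsor $\widetilde Z|_V$ is a limit of finite \'etale torsors, so there is a map $s:\widetilde V\to\widetilde Z$ over $V$.

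The space $\underline G\times\widetilde V$ is affinoid perfectoid. Its ring of integral elements is the ring of continuous maps $G\to Q^+$. It maps to $\widetilde Z\subset W$ by $(\gamma,x)\mapsto\gamma s(x)$, and this makes it a space over $C$. Pulling back $g$ and applying \eqref{Equ-reduction}, we obtain a locally constant map
\[
G\to Q^+/p,\qquad\gamma\mapsto\bar g(\gamma s).
\]
Choose $H$ such that these maps, for all $g$ and all $V$ in the cover, factor through $G/H$. Every geometric point of $V$ lifts to $\widetilde V$, and its lifts to $\widetilde Z$ form one $G$-orbit. This proves $(1)$.

Consider the $i$-th coefficient of $\prod_g\prod_{\gamma\in G/H}(t-\bar g(\gamma s))$. By (F4), it is the class of some $f'\in B'^{\circ}$, where $B'$ is finite \'etale over $B$, say of degree $m$. A geometric point $z$ of $V$ has $m$ lifts $z'$ to $\Spa(B',B'^{\circ})$. Each of them lifts further to $\widetilde V$, so $f'(z')\equiv a_i(z)\pmod p$ by $(1)$. The norm of $f'$ lies in $B^{\circ}$, and its value at $z$ is
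\[
\prod_{z'}f'(z')\equiv a_i(z)^m\pmod p.
\]
Let $N$ be a common multiple of the finitely many degrees $m$, and raise each norm to the power $N/m$. This proves $(2)$.
\end{proof}

\begin{prop}\label{Prop-semiaffine}
The space $Z$ has a formal model $\frakZ$ over $\Spf R$ such that $\frakZ_k$ is proper over an affine $R/\pi$-scheme of finite type. The same then holds for every admissible blow-up of $\frakZ$.
\end{prop}
\begin{proof}
By Lemma \ref{Lem-functions}, the function $(f_{i,\alpha}-f_{i,\beta})/p$ lies in $\calO^+(V_{\alpha}\cap V_{\beta})$. Choose a formal model $\frakZ$ over $\Spf R$ on which the $V_{\alpha}$ come from open formal subschemes, and on which these functions and the $f_{i,\alpha}$ are regular. For each $i$, the $f_{i,\alpha}$ glue to a function $f_i$ on $\frakZ_k$. We claim that
\[
(f_1,\dots,f_r):\frakZ_k\to\bA^r_{R/\pi}
\]
is proper. It is of finite type, and it is separated because $Z$ is \cite[I, Proposition 4.7]{BL}. So we have to check the following statement. If $\xi\in\frakZ_k$, and $\calO_w$ is a valuation ring of the residue field $k(\xi)$ containing the images of $R$ and of the $f_i$, then $\calO_w$ has a center on $\frakZ_k$.

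The reduction map is surjective on points of rank one. So there is a geometric point $z:\Spa(L,\calO_L)\to Z$ which reduces to $\xi$. Extend $\calO_w$ to a valuation ring of $\calO_L/\frakm_L$, and let $L^+\subset\calO_L$ be its preimage. Choose a lift $\tilde z$ of $z$ to $\widetilde Z$.

We first extend $\tilde z$ to $\Spa(L,L^+)$. The underlying point of $X$ extends, because $R$ maps into $L^+$. The point of $X'$ extends, because $b$ is proper. The point of $\widetilde X$ extends, because $P^+$ is the completion of an integral extension of $R$. The trivialization of $\calF$ extends by (F3). We obtain $\tilde z^+:\Spa(L,L^+)\to\widetilde\calM$.

Let $\gamma\in G$ and let $g$ be a coordinate. Since $\gamma\tilde z$ lies in $W$, we have $g(\gamma\tilde z)\in\calO_{L_{j(g)}}$. Its residue class is a root of the reduction of $\Phi_z$ modulo $\frakm_L$. By Lemma \ref{Lem-functions}$(2)$, the $N$-th powers of the non-leading coefficients of this monic polynomial are the elements $f_i(\xi)\in\calO_w$. So its roots lie in the valuation ring $L^+/\frakm_L$, and therefore $g(\gamma\tilde z)\in L^+_{j(g)}$.

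This shows that $\gamma\tilde z^+$ factors through $W$ for every $\gamma$. So $\tilde z^+$ factors through $\widetilde Z$. As $\Spa(L,L^+)$ is connected, its image in $\calM$ lies in $Z$. We obtain a map $\Spf L^+\to\frakZ$, and hence a map $\Spec(L^+/\frakm_L)\to\frakZ_k$ which sends the generic point to $\xi$. The image of the closed point is a center of $(L^+/\frakm_L)\cap k(\xi)=\calO_w$.

The last assertion holds because admissible blow-ups are proper.
\end{proof}

The hypothesis \eqref{Equ-Hartogs} now determines $Z$.

\begin{prop}\label{Prop-iso}
The map $Z\to X'$ is an isomorphism.
\end{prop}
\begin{proof}
Since $Z$ is smooth and connected, a function on $Z$ is determined by its restriction to the open subspace $\Sigma\simeq U$. By \eqref{Equ-Hartogs} and Lemma \ref{Lem-faithful}$(1)$, the maps $A\to\calO(Z)$ and $R\to\calO^+(Z)$ therefore have injective left inverses. Thus
\begin{equation}\label{Equ-functions}
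\calO(Z)=A,\qquad\calO^+(Z)=R.
\end{equation}

We next choose a model of $Z$ with an ample ideal sheaf. Embed $S'$ in a projective space over $A$, and let $\calS'$ be its closure in the projective space over $R$. The completion $\frakX'$ of $\calS'$ is a formal model of $X'$. Let $\frakZ$ be as in Proposition \ref{Prop-semiaffine}. After an admissible blow-up, it maps to $\frakX'$. The map $Z\to X'$ is \'etale, so the flattening theorem \cite[II, Theorem 4.1]{BL} gives an admissible blow-up $\frakX''\to\frakX'$ over which the strict transform of $\frakZ$ is flat. Replace $\frakZ$ by this strict transform.

Both $\frakZ_k$ and $\frakX''_k$ have pure dimension $d$. So the flat separated map $\frakZ_k\to\frakX''_k$ is quasi-finite, and hence quasi-affine. The formal scheme $\frakX''$ is the completion of a blow-up $\calS''$ of $\calS'$, which is integral, projective and birational over $\Spec R$. Let $\calI''$ be an ample line bundle on $\calS''$. The $R$-module $\rH^0(\calS'',\calI''^{-1})$ has rank one, so there is an injection $\calI''\to\calO_{\calS''}$. By flatness, the pullback $\calI$ of $\calI''$ to $\frakZ$ is an invertible ideal of $\calO_{\frakZ}$. The line bundle $\calI_k=\calI/\pi\calI$ is ample on $\frakZ_k$.

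By Proposition \ref{Prop-semiaffine}, Serre's theorems apply to $\frakZ_k$. Fix $m$ such that $\calI_k^m$ is globally generated and $\rH^1(\frakZ_k,\calI_k^m)=0$. The exact sequences
\[
0\to\calI_k^m\xrightarrow{\pi^l}\calI^m/\pi^{l+1}\to\calI^m/\pi^l\to0
\]
show that $\rH^0(\frakZ,\calI^m)$ surjects onto $M=\rH^0(\frakZ_k,\calI_k^m)$. On the other hand,
\[
\rH^0(\frakZ,\calI^m)\subset\rH^0(\frakZ,\calO_{\frakZ})\subset\calO^+(Z)=R
\]
by \eqref{Equ-functions}. As $R$ is Noetherian, $M$ is a finite $R/\pi$-module. Since $M$ generates the line bundle $\calI_k^m$, the ring $\calO(\frakZ_k)$ acts faithfully on $M$. So $\calO(\frakZ_k)$ is finite over $R/\pi$.

The proper map of Proposition \ref{Prop-semiaffine} factors through $\Spec\calO(\frakZ_k)$. Hence $\frakZ_k$ is proper over $\Spec\calO(\frakZ_k)$, and therefore over $R/\pi$. The quasi-finite map $\frakZ_k\to\frakX''_k$ is then proper, and so finite. It follows that $\frakZ\to\frakX''$ is finite and that $Z\to X'$ is finite \'etale. As $b$ is proper and birational, the degree of $Z\to X'$ is the rank of $\calO(Z)$ over $A$. By \eqref{Equ-functions}, this rank is one.
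\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm-local}]
By Proposition \ref{Prop-iso}, the section $U\to\calM$ extends to $X'$. The extension is unique, because $\calM\to X'$ is separated and \'etale and $X'$ is connected. This gives the first assertion, with a $\Zp$-local system $\bT$ on $X'$.

By GAGA over $A$, the local system $\bT$ comes from a representation of $\pi_1(S')$. Restrict it to $S^{\circ}$. The scheme $\Spec A$ is regular, and the complement of $S^{\circ}$ has codimension at least two. So $\pi_1(S^{\circ})=\pi_1(\Spec A)$ by the theorem of Zariski and Nagata. We obtain a $\Zp$-local system on $X$ which agrees with $\bT$ on the analytification of $S^{\circ}$. In particular, it agrees with $\bL$ on $U$.
\end{proof}

Taking $X'=X$ and $\calE=\calF$, we obtain the following statement.

\begin{cor}\label{Cor-Hartogs}
Let $\calF$ be a vector bundle on $\FF_X$. A $\Zp$-local system $\bL$ on $U$, together with an isomorphism $\bL\otimes\calO\simeq\calF|_U$, extends uniquely to $X$. \qed
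\end{cor}

\section{Crystalline local systems and filtered $F$-isocrystals}\label{Sec-crystalline}

Let $\frakX$ be a smooth $p$-adic formal scheme over $\calO_K$, and let $\frakU\subset\frakX$ be an open formal subscheme such that $\frakX_k\setminus\frakU_k$ has codimension at least two in $\frakX_k$. Let $X$ and $U$ be the generic fibers. In this section we prove our main theorem.

\begin{thm}\label{Thm-purity}
The restriction functor $\LS^{\cris}(X,\Zp)\to\LS^{\cris}(U,\Zp)$ is an equivalence.
\end{thm}

We first recall what we need about crystalline local systems; see \cite[\S2]{GR} and \cite[\S7]{Sch13}. Let $\calD$ be a convergent $F$-isocrystal on $\frakX_k$ over $W(k)[1/p]$. It gives a vector bundle with integrable connection $(E,\nabla)$ on $X$. Evaluating $\calD$ on the crystalline period sheaf gives a $\varphi$-module $\bB^+_{\cris}(\calD)$, and hence a vector bundle $\calE(\calD)$ on $\FF_X$. The completion of $\calE(\calD)$ along $\infty$ is
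\[
\bM_0(E)=(E\otimes\calO\bB^+_{\dR})^{\nabla=0}.
\]
Let $\Fil^{\bullet}$ be a finite filtration of $E$ by subbundles which satisfies Griffiths transversality. By \cite[Theorems 7.2, 7.6]{Sch13}, which hold on any smooth rigid space over $K$,
\[
\bM(E,\Fil)=\Fil^0(E\otimes\calO\bB_{\dR})^{\nabla=0}
\]
is a locally free $\bB^+_{\dR}$-lattice in $\bM_0(E)\otimes\bB_{\dR}$.

A $\Zp$-local system $\bL$ is \emph{crystalline} if, for some $\calD$, there is a $\varphi$-equivariant isomorphism $\bL\otimes\bB_{\cris}\simeq\bB_{\cris}(\calD)$. In that case $\bL$ is de Rham, its de Rham bundle is $(E,\nabla)$ with a filtration as above, and the isomorphism identifies $\bL\otimes\bB^+_{\dR}$ with $\bM(E,\Fil)$. We then say that $(\calD,\Fil)$ is \emph{associated} with $\bL$. In terms of the curve,
\begin{equation}\label{Equ-association}
\bL\otimes\calO\ \text{ is the modification of }\calE(\calD)\text{ given by the lattice }\bM(E,\Fil).
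\end{equation}
Being crystalline is a Zariski local condition on $\frakX$. We call $\frakX=\Spf R$ \emph{small} if it is connected and \'etale over a formal torus. We use the following two theorems.

\begin{thm}[{Shiho \cite[Theorem 3.1]{Shi}}]\label{Thm-Shiho}
Let $Y$ be a smooth separated $k$-scheme of finite type, and let $Y'\subset Y$ be an open subscheme whose complement has codimension at least two. Then restriction from $Y$ to $Y'$ is an equivalence on convergent $F$-isocrystals.
\end{thm}

\begin{thm}[{Moon \cite[Theorem 1.2]{Moon}}]\label{Thm-Moon}
Let $\Spf R$ be small. A $\Zp$-local system on its generic fiber is crystalline if and only if its restriction to the fraction field of the completion of $R_{(\pi)}$ is crystalline.
\end{thm}

Suppose now that $\frakX=\Spf R$ is small, and put $A=R[1/p]$. The rings $R/\pi^m$ are Cohen--Macaulay, so $\rH^0(\frakU,\calO/\pi^m)=R/\pi^m$ for all $m$. Hence $\calO(U)=A$, and we are in the situation of Section \ref{Sec-local}. The next lemma is a form of Levi's theorem on the extension of meromorphic functions. We include the short proof.

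\begin{lem}\label{Lem-Levi}
Let $E$ be a finite projective $A$-module, regarded as a vector bundle on $X$, and let $F\subset E|_U$ be a subbundle. Then the submodule $N=\rH^0(U,F)$ of $E$ satisfies $N|_U=F$.
\end{lem}
\begin{proof}
Let $q$ be the rank of $E|_U/F$. Choose a reflexive coherent sheaf $\calQ$ on $\frakU$ with generic fiber $E|_U/F$, and put $M=\rH^0(\frakU,\calQ)$. This is a torsion-free and $\pi$-adically separated $R$-module. The sheaf $\calQ/\pi$ is torsion-free of rank $q$ on the integral quasi-affine scheme $\frakU_k$, so it embeds in $\calO_{\frakU_k}^q$. Hence
\[
M/\pi M\subset\rH^0(\frakU_k,\calQ/\pi)\subset(R/\pi)^q.
\]
As $R$ is Noetherian and $\pi$-adically complete, $M$ is finite over $R$. Localizing at $(\pi)$, we see that its rank is at most $q$.

The module $N$ is the kernel of $E\to M[1/p]$. So $E/N$ is torsion-free of rank at most $q$, and the same holds for $(E/N)|_U$. This sheaf surjects onto the bundle $E|_U/F$ of rank $q$. The surjection is therefore an isomorphism.
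\end{proof}

\begin{prop}\label{Prop-extend}
If $\frakX$ is small, every crystalline $\Zp$-local system $\bL$ on $U$ extends to a crystalline $\Zp$-local system on $X$.
\end{prop}
\begin{proof}
By Theorem \ref{Thm-Shiho}, the $F$-isocrystal of $\bL$ is the restriction of an $F$-isocrystal $\calD$ on $\frakX_k$. Let $(E,\nabla)$ be the corresponding connection on $X$, and let $\Fil^{\bullet}\subset E|_U$ be the Hodge filtration of $\bL$. By Lemma \ref{Lem-Levi}, there is a filtration of $E$ by $A$-submodules $N^i$ with $N^i|_U=\Fil^i$.

The locus in $\Spec A$ where all the $E/N^i$ are locally free is a dense open subscheme, and its analytification contains $U$. Over this locus, the $N^i$ define a section of a flag bundle of $E$. Take the closure of this section. Since $A$ is excellent of characteristic zero, we can resolve the singularities of the closure by a blow-up which does not change its regular locus \cite{Tem}. We obtain $S'\to\Spec A$ and $b:X'\to X$ as in Section \ref{Sec-local}, together with a filtration $\Fil'^{\bullet}$ of $E'=b^*E$ by subbundles which extends $\Fil^{\bullet}$.

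The maps $\Fil'^i\to(E'/\Fil'^{i-1})\otimes\Omega^1_{X'}$ induced by $b^*\nabla$ are $\calO_{X'}$-linear and vanish on $U$. As $X'$ is smooth and connected, they vanish everywhere. So $\Fil'^{\bullet}$ satisfies Griffiths transversality. The natural map $b^*\bM_0(E)\to\bM_0(E')$ is an isomorphism, because both sides are locally free over $\bB^+_{\dR}$ and it reduces to the identity of $E'\otimes\widehat{\calO}_{X'}$. We may therefore glue the lattice $\bM(E',\Fil')$ to $b^*\calE(\calD)$ along $\infty$, by the Beauville--Laszlo lemma. The result is a modification $\calF$ of $b^*\calE(\calD)$ on $\FF_{X'}$.

By \eqref{Equ-association} we have $\calF|_U\simeq\bL\otimes\calO$. Theorem \ref{Thm-local} now extends $\bL$ to a $\Zp$-local system on $X$. The generic point of $\frakX_k$ lies in a small open of $\frakU$, so the extension is crystalline by Theorem \ref{Thm-Moon}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm-purity}]
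The small opens form a basis of $\frakX$. By Lemma \ref{Lem-faithful}$(2)$, restriction to $\frakU$ is fully faithful on $\Zp$-local systems over each small open, and hence over every open of $\frakX$. This proves full faithfulness. It also shows that the extensions given by Proposition \ref{Prop-extend} on a cover by small opens are uniquely isomorphic on the overlaps, compatibly with their restrictions to $U$. So they glue to a crystalline $\Zp$-local system on $X$.
\end{proof}

\section{Prismatic purity}\label{Sec-prismatic}

We keep the notation of Section \ref{Sec-crystalline}. An \emph{analytic prismatic $F$-crystal} on $\frakX$ assigns to each prism $(B,I)$ of the absolute prismatic site a vector bundle on $\Spec B\setminus V(p,I)$, with a Frobenius which is an isomorphism after inverting $I$, compatibly with base change. By \cite[Theorem A]{GR} (see also \cite{DLMS}), \'etale realization is an equivalence from the category of these objects to $\LS^{\cris}(X,\Zp)$. It commutes with restriction to opens. So Theorem \ref{Thm-purity} can be restated as follows.

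\begin{cor}\label{Cor-prismatic}
Restriction from $\frakX$ to $\frakU$ is an equivalence on analytic prismatic $F$-crystals. \qed
\end{cor}

\begin{cor}\label{Cor-admissible}
Let $\calD$ be an $F$-isocrystal on $\frakX_k$ with connection $(E,\nabla)$ on $X$. Let $\Fil^{\bullet}$ be a filtration of $E|_U$ such that $(\calD|_{\frakU_k},\Fil)$ is associated with a $\Zp$-local system on $U$. Then $\Fil^{\bullet}$ extends uniquely to a filtration of $E$ by subbundles. The resulting filtered $F$-isocrystal is associated with a $\Zp$-local system on $X$.
\end{cor}
\begin{proof}
Extend the local system by Theorem \ref{Thm-purity}. The $F$-isocrystal of the extension agrees with $\calD$ on $\frakU_k$, so it is $\calD$ by Theorem \ref{Thm-Shiho}. Its Hodge filtration extends $\Fil^{\bullet}$. The extension of the filtration is unique, because $U$ meets every connected component of the smooth space $X$.
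\end{proof}

\begin{cor}\label{Cor-geometric}
$(1)$ For a smooth proper morphism $f:\frakY\to\frakU$, the local systems $R^if_{\eta*}\Zp$ modulo torsion extend to crystalline local systems on $X$.

$(2)$ If $e<p-1$, restriction from $\frakX$ to $\frakU$ is an equivalence on $p$-divisible groups.
\end{cor}
\begin{proof}
$(1)$ These local systems are crystalline by \cite[Theorem B]{GR}, so Theorem \ref{Thm-purity} applies.

$(2)$ On a small open, the Tate module is a fully faithful functor on $p$-divisible groups by Tate's theorem \cite{Tate}. For $e<p-1$, its essential image consists of the crystalline $\Zp$-local systems with Hodge--Tate weights in $[0,1]$, by \cite{LM}. By gluing, the same holds on $\frakX$ and on $\frakU$. The Hodge--Tate weights are locally constant, so the assertion follows from Theorem \ref{Thm-purity}.
\end{proof}

We finish by checking that the hypotheses of Theorem \ref{Thm-purity} are needed. Codimension one is excluded by Kummer covers of the formal multiplicative group of degree prime to $p$. In the two examples below, $\frakX=\Spf\calO_K\langle x,y\rangle$ and $\frakU$ is the complement of the origin.

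\begin{exam}\label{Exam-rational}
The lattice is needed. Let $\calD$ be a constant $F$-isocrystal of rank two whose bundle at each geometric point is $\calO(1/2)$. A line subbundle of $\calO(1/2)$ has degree at most zero. So every subsheaf of colength one is semistable of slope zero. By (F1), the tautological filtration on $\bP^1$ therefore gives a $\Qp$-local system. This is the local system of the Gross--Hopkins period map. Its pullback along $(x:y):U\to\bP^1$ is a crystalline $\Qp$-local system with $F$-isocrystal $\calD$. It has no crystalline extension to $X$, because the Hodge filtration of an extension would extend the map $(x:y)$ across the origin.
\end{exam}

\begin{exam}\label{Exam-finite}
The crystalline condition is needed. The formula $t=w^p/p+p/w$ defines a finite \'etale map $q$ of degree $p+1$ from the annulus $|p|\leq|w|\leq|p|^{1/p}$ to the closed unit disc $\bD$. It maps the circle $|w|=|p|$ isomorphically onto the circle $|t|=1$. Let $\ell\nmid p(p+1)$ be a prime, and let $\calA$ be the kernel of the trace $q_*\bF_{\ell}\to\bF_{\ell}$. Then $\rH^0(\bD_C,\calA)=0$, but $\calA$ has a non-zero section $a$ over $|t|=1$.

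Glue the trivial $\calA\boxtimes\calA$-torsors on $\{|x|=1\}$ and $\{|y|=1\}$ by $a\boxtimes a$. We obtain a torsor $Y\to U$. It is non-trivial over $C$, since $\calA\boxtimes\calA$ has no non-zero section on either piece. But $\rH^1(X_C,\calA\boxtimes\calA)=0$ by the K\"unneth formula. By Lemma \ref{Lem-faithful}$(2)$, it follows that $Y$ does not extend to a finite \'etale cover of $X$. The same lemma shows that $\pi_1(U)\to\pi_1(X)$ is surjective, so its kernel acts non-trivially on the fiber of $Y$. Hence the direct image of $\Zp$ along $Y\to U$ does not extend to $X$.
\end{exam}

\end{document}
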